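\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\beps}{\boldsymbol{\epsilon}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}

\title{The exact rate of sequential Gaussian approximation\\ for nonstationary time series in high dimensions}
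\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The partial sums of a $d$-variate nonstationary time series, with $q>2$ moments and physical dependence of order $h^{-\beta}$ at lag $h$, $\beta>1$, are coupled with sums of independent Gaussian vectors at the rate $(d/n)^{\min(1/2-1/q,\,1-1/\beta)}$.
The bound has no logarithmic factor and needs no condition on the covariance matrices.
It is shown to be optimal up to a constant for all $q$, all $\beta$, and all $2\le d\le n$.
The optimal exponent for the effect of nonstationarity is also determined.
\end{abstract}

\section{Introduction}

When the dimension $d$ of centered random vectors $X_1,\ldots,X_n$ grows with $n$, or their distribution changes over time, the partial sums need not have a weak limit.
A substitute for Donsker's theorem is then a coupling with independent Gaussian vectors $Y_t$ for which
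\begin{align}
\max_{k\le n}\Big|\frac{1}{\sqrt n}\sum_{t=1}^k (X_t-Y_t)\Big| \label{eqn:intro}
\end{align}
is small, where $|\cdot|$ is the Euclidean norm.

In fixed dimension and with $q$ finite moments, the best possible order of \eqref{eqn:intro} is $n^{1/q-1/2}$.
For independent summands it is attained by \citet{KMT} and \citet{Sakhanenko} if $d=1$. The multivariate versions, surveyed by \citet{Zaitsev}, restrict the covariance matrices and involve large powers of $d$.
For time series, suppose that the physical dependence measure of \citet{Wu2005} decays like $h^{-\beta}$.
The optimal order was obtained by \citet{BLW} for stationary scalar series, and by \citet{KW} for nonstationary vector series with nondegenerate covariances; see \citet{BKW} for scalar series without the latter condition. These results need $\beta$ to grow linearly with $q$.
Recently, \citet{LiWu} showed that $\beta>\frac32-\frac1q$ is the sharp condition for a fixed stationary series in fixed dimension.

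For growing dimension, the full sum is studied by \citet{Zhai}, \citet{EMZ} and \citet{Fang} under independence, and by \citet{LYZ} under dependence. \citet{Fang} also bound \eqref{eqn:intro} for iid vectors, with order $n^{-1/4}\log n$ in the sample size.
The work closest to ours is that of \citet{MS}. For nonstationary series with arbitrary covariances, they bound \eqref{eqn:intro} by a multiple of $\sqrt{\log n}\,(d/n)^{\chi_0}$, where $\chi_0\le\frac{q-2}{6q-4}<\frac16$. They ask for a result which has both the optimal order in $n$ and a good dependence on $d$.

In this paper we determine the exact rate in the model of \citet{MS}. It is
\begin{align*}
(d/n)^{\chi},\qquad \chi=\min\Big(\frac12-\frac1q,\;1-\frac1\beta\Big).
\end{align*}
The upper bound, Theorem \ref{thm:main}, holds for all $q>2$ and $\beta>1$, without logarithmic factors. In particular, the optimal order in $n$ is attained as soon as $\beta\ge 2q/(q+2)$, and $\beta=2$ suffices for every $q$.
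Theorem \ref{thm:lower} gives a matching lower bound for all $2\le d\le n$.
The exponent $1-1/\beta$ comes from an obstruction which appears to be new: a coordinate with small variance may be a nonlinear function of the path of a coordinate with large variance.
We also treat the approximation by local long-run covariances, on which statistical applications are based, and find its optimal dependence on the degree of nonstationarity.

The proof uses several known ideas. As in \citet{EMZ}, all innovations are revealed simultaneously by a continuous martingale. The fluctuation of its covariance is turned into a velocity field by Gaussian integration by parts, in the spirit of \citet{LNP} and \citet{Bonis}. The series is split according to the range of dependence, as in \citet{LXW} and \citet{LiWu}, and according to size. Degenerate covariances are handled by a linear feedback recursion of least-mean-squares type, related to the self-balancing walk of \citet{ALS}. The main new step is a bilinear estimate for the interaction of two parts of different size, Proposition \ref{prop:pair}.

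Section \ref{sec:upper} contains the model and the approximation theorem, Section \ref{sec:lower} the lower bounds, and Section \ref{sec:proofs} all proofs.

\paragraph*{Notation:}
We write $|\cdot|$ for the Euclidean and the Frobenius norm, $\|\cdot\|_\op$ for the operator norm, and $\|U\|_p=(\E|U|^p)^{1/p}$.
For a matrix $A$, let $A^{\otimes2}=AA^T$. The order of positive semidefinite matrices is $\preceq$.
Constants $c,C>0$ may change from line to line. They depend only on $q$, $\beta$, and auxiliary exponents $p$, $\varepsilon$.

\section{Strong approximation for time series}\label{sec:upper}

Let $\epsilon_i$, $i\in\mathbb Z$, be iid uniform on $[0,1]$, and $\beps_t=(\epsilon_t,\epsilon_{t-1},\ldots)$.
We consider centered random vectors $X_t=G_t(\beps_t)\in L_q$, $t=1,\ldots,n$, with measurable kernels $G_t:\R^\infty\to\R^d$, and put $S_k=\sum_{t\le k}X_t$.
For a function $F$ of the innovations, let $F^{(i)}$ be its value when $\epsilon_i$ is replaced by an independent copy.
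The physical dependence measure is $\theta_h=\max_t\|X_t-X_t^{(t-h)}\|_q$, and we assume that
\begin{align}
\sum_{h\ge m}\theta_h\le\Theta\,(m+1)^{1-\beta},\qquad m\ge0. \tag{A.1}\label{A1}
\end{align}
Up to a constant, this is implied by the bound $\theta_h\le\Theta(h\vee1)^{-\beta}$ assumed by \citet{MS}.
For the second part of the theorem we also use their measure of nonstationarity, a number $\Gamma\ge1$ with
\begin{align}
\sum_{t=2}^n\|G_t(\beps_0)-G_{t-1}(\beps_0)\|_2\le\Gamma\,\Theta. \tag{A.2}\label{A2}
\end{align}
Let $\cP_t=\E(\cdot\,|\beps_t)-\E(\cdot\,|\beps_{t-1})$. The Gaussian covariances will be either those of $D_t=\cP_tS_n$, as in \citet{WuZhou}, or the local long-run covariances $\Sigma_t=\sum_{h\in\mathbb Z}\Cov(G_t(\beps_0),G_t(\beps_h))$.
Define the exponents
\begin{align*}
\chi=\min\Big(\frac12-\frac1q,\;1-\frac1\beta\Big),\qquad
\xi=\min\Big(\frac12,\;\frac{2\beta-2}{2\beta+1}\Big),
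\end{align*}
and define $r\in(2,q]$ by $1/r=1/2-\chi$.

\begin{theorem}\label{thm:main}
Suppose that \eqref{A1} holds for some $q>2$ and $\beta>1$.
On a suitable probability space there are $(X_t')_{t\le n}$, distributed as $(X_t)_{t\le n}$, and independent $Y_t\sim\mathcal N(0,\Cov(D_t))$, such that
\begin{align}
\Big\|\max_{k\le n}\Big|\frac1{\sqrt n}\sum_{t=1}^k(X_t'-Y_t)\Big|\Big\|_r\le C\,\Theta\Big(\frac dn\Big)^{\chi}. \label{eqn:main1}
\end{align}
If \eqref{A2} holds as well, there is a coupling with independent $Y_t^*\sim\mathcal N(0,\Sigma_t)$ such that
\begin{align}
\Big\|\max_{k\le n}\Big|\frac1{\sqrt n}\sum_{t=1}^k(X_t'-Y_t^*)\Big|\Big\|_r\le C\,\Theta\Big[\Big(\frac dn\Big)^{\chi}+\Big(\frac\Gamma n\Big)^{\xi}\Big]. \label{eqn:main2}
\end{align}
The constant $C$ depends only on $q$ and $\beta$.
\end{theorem}

\begin{remark}
Let $\beta\ge2q/(q+2)$, so that $r=q$. This includes independent vectors.
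Under the usual scaling $\Theta\asymp\sqrt d$, the bound \eqref{eqn:main1} tends to zero if $d=o(n^{(q-2)/(2q-2)})$.
For large $q$ this exponent approaches $\frac12$. The corresponding limits in \citet{MS} are $\frac14$ for time series and $\frac13$ for independent vectors.
\end{remark}

\begin{remark}
In \citet{MS}, and in the refinement by \citet{Mies2024} which covers all $\beta>1$, a power of $\Gamma$ multiplies the whole error. In \eqref{eqn:main2} the effects of dimension and nonstationarity are additive. For bounded $\Theta$, the error tends to zero whenever $d=o(n)$ and $\Gamma=o(n)$.
\end{remark}

\section{Lower bounds}\label{sec:lower}

The rate in \eqref{eqn:main1} cannot be improved, even if the Gaussian vectors may be dependent and their covariances may be chosen freely.

\begin{theorem}\label{thm:lower}
Let $q>2$ and $\beta>1$. There are $c>0$ and $n_0$, depending only on $q$ and $\beta$, such that the following holds for $n\ge n_0$.
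\begin{enumerate}
\item[(i)] For each $2\le d\le n$ there is a series satisfying \eqref{A1} with $\Theta=1$ for which the $L_2$ norm of \eqref{eqn:intro} is at least $c(d/n)^\chi$, under every coupling with a centered, jointly Gaussian sequence $(Y_t)$.
For $d=2$ the series can be taken stationary. For $\beta\ge2q/(q+2)$ it can be taken iid, and $d=1$ is allowed.
\item[(ii)] For each $1\le\Gamma\le n$ there is a scalar series satisfying \eqref{A1} and \eqref{A2} with $\Theta=1$ for which the $L_2$ norm of \eqref{eqn:intro} is at least $c(\Gamma/n)^\xi$, under every coupling with independent $Y_t\sim\mathcal N(0,\Sigma_t)$.
\end{enumerate}
\end{theorem}

The examples also satisfy the pointwise decay assumption of \citet{MS}.

\begin{remark}
Let $\frac32-\frac1q<\beta<\frac{2q}{q+2}$. By \citet{LiWu}, every fixed stationary series then admits the order $n^{1/q-1/2}$. The uniform version of their result assumes that the positive eigenvalues of the long-run covariance are bounded away from zero.
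Theorem \ref{thm:lower}(i) shows that without an assumption of this kind there is no uniform $L_2$ bound of that order, even for stationary bivariate series.
\end{remark}

\begin{remark}
For $\beta\ge2q/(q+2)$, both bounds of Theorem \ref{thm:main} are sharp for all $d,\Gamma\le n$.
For smaller $\beta$, our lower bounds leave two cases open. They do not cover $d=1$, and for growing $d$ they do not show that \eqref{eqn:main2} is sharp when $\Gamma$ is small.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Preliminaries}

A \emph{path} is a vector $x=(x_1,\ldots,x_n)\in(\R^d)^n$, with $x_0=0$. Put $|x|_*=\max_k|x_k|$ and $\|x\|_{p,*}=\||x|_*\|_p$.
For a matrix $A$ with $nd$ rows, $A_k$ is its $k$-th group of $d$ rows.
Let $\cW(x,y)$ be the minimum of $\|x-y\|_{q,*}$ over all couplings of two random paths. This is a metric on laws.
For a centered random path $x$, let $x^g$ be a centered Gaussian path with the same covariance. For several paths we choose these versions jointly, so that $x\mapsto x^g$ is linear.

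For independent random vectors $U_i$ and $p\ge2$, we use the dimension-free Rosenthal and Marcinkiewicz--Zygmund inequalities
\begin{align}
\Big\|\max_k\Big|\sum_{i\le k}(U_i-\E U_i)\Big|\Big\|_p
\le C\Big\|\Big(\sum_i|U_i|^2\Big)^{\frac12}\Big\|_p
\le C\Big(\sum_i\E|U_i|^2\Big)^{\frac12}+C\Big(\sum_i\E|U_i|^p\Big)^{\frac1p}, \label{eqn:ros}
\end{align}
as well as the Burkholder and Burkholder--Davis--Gundy (BDG) inequalities in Hilbert space; see \citet{Pinelis}.
If $|U_i|\le b$ for all $i$, the last term in \eqref{eqn:ros} may be replaced by $Cb$.
By the triangle inequality, \eqref{eqn:ros} remains true for a family that is a union of three independent families.

\begin{lemma}\label{lem:chain}
Let $p>2$, and let $x$ be a random path with $\|x_k-x_j\|_p^2\le\sum_{j<i\le k}\sigma_i^2$ for $0\le j<k\le n$, where $\sum_i\sigma_i^2\le\sigma^2$.
Then $\|x\|_{p,*}\le C\sigma$. If also $\max_k\|x_k\|_p\le\rho$, then $\|x\|_{p,*}\le C\rho^{1-2/p}\sigma^{2/p}$.
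\end{lemma}
\begin{proof}
The first claim is the maximal inequality of \citet[Thm.~1]{Moricz}, applied to the real sequence $|x_k|$.
For the second we may assume $\rho\le\sigma$. Group the indices $k$ by the integer part of $\sum_{i\le k}\sigma_i^2/\rho^2$. There are at most $2\sigma^2/\rho^2$ groups, and by the first claim the maximum over each has $L_p$ norm at most $C\rho$. Now sum the $p$-th powers.
\end{proof}

The next lemma approximates a step function by an element of the Cameron--Martin space of a Gaussian random walk, uniformly in the covariances of the walk.
Let $\sS$ be the partial sum operator on $(\R^d)^n$, and $\sJ_i$ its $i$-th group of columns, so that $(\sJ_ix)_k=x\one(k\ge i)$.
Given $d\times d$ matrices $\Omega_i\succeq0$ and $\eta>0$, put $\sD=\operatorname{diag}(\Omega_1^{1/2},\ldots,\Omega_n^{1/2})$ and
\begin{align*}
\sA=\sS\sD,\qquad \sQ^\eta=(\Id+\eta\sD\sA)^{-1},\qquad \sR^\eta=\sA\sQ^\eta,\qquad H_i^\eta=\eta\,\sQ^\eta\sD\sJ_i .
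\end{align*}
Further, let $\Psi_k=(\Id+\eta\Omega_k)^{-1}$, and $\Phi_{k,i}=\Psi_k\cdots\Psi_i$ for $k\ge i$, and $\Phi_{k,i}=0$ for $k<i$.

\begin{lemma}\label{lem:filter}
\begin{enumerate}
\item[(a)] $\|\sQ^\eta\|_\op\le1$, and $|\sR^\eta_k-\sR^\eta_j|^2\le|\sA_k-\sA_j|^2=\sum_{j<i\le k}\tr\Omega_i$.
\item[(b)] $\sum_iH_i^\eta\Omega_i(H_i^\eta)^T\preceq\Id$, and $H_i^\eta-H_i^{\eta/2}=\frac12\sQ^{\eta/2}H_i^\eta$.
\item[(c)] The path $y=\sR^\eta x$ solves $y_k=\Psi_k(y_{k-1}+\Omega_k^{1/2}x_k)$, and $|\sR_k^\eta|^2=\sum_i|\Phi_{k,i}\Omega_i^{1/2}|^2\le d/\eta$.
\item[(d)] $(\sJ_i-\sA H_i^\eta)_k=\Phi_{k,i}$, $\|\sA_kH_i^\eta\|_\op\le2$, and $\|H_i^\eta\|_\op^2\le\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\sS+\sS^T\succeq0$, we have $|z+\eta\sD\sA z|^2\ge|z|^2+|\eta\sD\sA z|^2$ for all $z$. Hence $\sQ^\eta$ exists, and both $\sQ^\eta$ and $\Id-\sQ^\eta$ are contractions. This gives (a).
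The sum in (b) equals $(\Id-\sQ^\eta)^{\otimes2}$, and the identity in (b) follows from $2\sQ^\eta-\sQ^{\eta/2}=\sQ^{\eta/2}\sQ^\eta$.

For (c), note that $\sQ^\eta x=x-\eta\sD y$, so $y_k-y_{k-1}=\Omega_k^{1/2}x_k-\eta\Omega_ky_k$.
We have $\eta\Psi_i\Omega_i\Psi_i\preceq\Id-\Psi_i^2$, and telescoping yields $\eta\sum_i\Phi_{k,i}\Omega_i\Phi_{k,i}^T\preceq\Id$. Now take the trace.

For (d), let $h=H_i^\eta x$ and $y=\sJ_ix-\sA h$. Then $h=\eta\sD y$, so $y_k-y_{k-1}=x\one(k=i)-\eta\Omega_ky_k$, that is, $y_k=\Phi_{k,i}x$.
Telescoping in $k$ with the same matrix inequality gives $|h|^2=\eta^2\sum_ky_k^T\Omega_ky_k\le\eta|x|^2$.
\end{proof}

\subsection{Reduction to a continuous martingale}\label{sec:reduction}

Condition \eqref{A1} remains true if $(q,\beta)$ is replaced by the smaller pair $(r,2r/(r+2))$, which has the same $\chi$. For the proof of \eqref{eqn:main1} we therefore assume that
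\begin{align*}
\beta=\frac{2q}{q+2},\qquad\Theta=1,\qquad\text{and put}\quad\tau=(n/d)^{1/q}.
\end{align*}
Without the normalization by $\sqrt n$, the error to be achieved is $C\sqrt d\,\tau$.
Burkholder's inequality gives, for every set $J\subset\mathbb Z$,
\begin{align}
\|F-\E(F|\epsilon_j,\,j\in J)\|_q^2\le C\sum_{i\notin J}\|F-F^{(i)}\|_q^2. \label{eqn:ES}
\end{align}
In particular, $\|S_k-S_j\|_q^2\le C(k-j)$. Also $\|D_t\|_2\le1$. By Lemma \ref{lem:chain}, any coupling has error at most $C\sqrt n$, which settles the case $d\ge n$. So let $\tau\ge1$.
Since $\frac32-\beta<\frac1q$, we can fix $\delta\in(0,\frac1q)$ with $\frac32-\beta+\delta q(\beta-1)\le\frac1q-\delta$.

\underline{Boundary terms:}
Let $I$ be an interval of length at most $2m$. We write $i<I$ if $i<\min I$, and $t>I$ if $t>\max I$. By \eqref{A1},
\begin{align}
\sum_{i<\min I-m}\Big(\sum_{t\in I}\theta_{t-i}\Big)^2\le 2m\Big(\sum_{h>m}\theta_h\Big)^2\le 2m^{3-2\beta}. \label{eqn:far}
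\end{align}
Together with $\sum_{h\le 2m}h^{2-2\beta}\le Cm^{2/q-2\delta}$, this yields
\begin{align}
\sum_{i<I}\Big(\sum_{t\in I}\theta_{t-i}\Big)^2+\sum_{i\in I}\Big(\sum_{t>I}\theta_{t-i}\Big)^2\le C|I|^{2/q-2\delta}. \label{eqn:boundary}
\end{align}
Call a centered path $x$ \emph{negligible} if $\|x_k-x_j\|_q\le C(k-j)^{1/q-\delta}$ for all $j<k$. Then $x^g$ is negligible too, and dyadic decomposition gives
\[
\|x\|_{q,*}\le C\sum_{l\ge0}(n/2^l)^{1/q}\,2^{l(1/q-\delta)}\le Cn^{1/q}\le C\sqrt d\,\tau.
\]
We have $\|\cP_iX_t\|_q\le\theta_{t-i}$, and
\begin{align}
\sum_{t\in I}X_t-\sum_{i\in I}\cP_iS_n=\sum_{i<I}\sum_{t\in I}\cP_iX_t-\sum_{i\in I}\sum_{t>I}\cP_iX_t. \label{eqn:mart}
\end{align}
By Burkholder's inequality and \eqref{eqn:boundary}, the partial sums of $X_t-D_t$ are negligible. The $D_t$ are uncorrelated, so their Gaussian versions are independent. Thus \eqref{eqn:main1} follows once we show that $\cW(S,S^g)\le C\sqrt d\,\tau$.

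\underline{Finite memory and finite state space:}
Let $m_*=2^L\le n$ be the largest power of two not exceeding $\tau^{(q+2)/2}$.
We replace the $X_t$ by conditional expectations three times. None of these steps increases $\theta_h$.

First, condition $X_t$ on $\epsilon_{t-m_*},\ldots,\epsilon_t$. For each $h$, the vectors $\E(X_t|\epsilon_{t-h},\ldots,\epsilon_t)-\E(X_t|\epsilon_{t-h+1},\ldots,\epsilon_t)$ are reverse martingale differences in $t$, with $L_q$ norm at most $\theta_h$. Summing over $h>m_*$, we see that $S_k-S_j$ changes by at most $C\sqrt{k-j}\,m_*^{1-\beta}$ in $L_q$. By Lemma \ref{lem:chain}, $S$ and $S^g$ change by at most $C\sqrt n\,m_*^{1-\beta}\le C\sqrt d\,\tau$.
Second, condition on $\epsilon_1,\ldots,\epsilon_n$. The change is negligible by \eqref{eqn:ES} and \eqref{eqn:boundary}.
Third, condition on a large finite number of binary digits of each $\epsilon_i$. The change is arbitrarily small by martingale convergence.
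We may thus assume that $\epsilon_1,\ldots,\epsilon_n$ are uniform on a finite set $\mathcal X$, and that $X_t$ depends only on those $\epsilon_i$ with $1\vee(t-m_*)\le i\le t$.

\underline{Embedding:}
Let $(\mu_i,B_i)$, $i\le n$, be independent copies of the Wright--Fisher diffusion on the probability vectors over $\mathcal X$, together with its driving Brownian motion \citep[Ch.~10]{EK}. That is, $\mu_i$ starts at the uniform distribution and is a weak solution of
\[
d\mu_i(x)=\sum_{y\in\mathcal X}\big(\one(x=y)-\mu_i(x)\big)\sqrt{\mu_i(y)}\,dB_i^y .
\]
We denote its time by $s$. For $x\ne y$, It\^o's formula gives $\E\,\mu_i(x)\mu_i(y)=e^{-s}|\mathcal X|^{-2}$.
Hence the martingale $\mu_i$ converges to a point mass, whose location we take as $\epsilon_i$. Given the past at time $s$, the innovations have the law $\bigotimes_i\mu_i$.

For $F:\mathcal X^n\to\R^d$, let $F_{i,x}(s)$ be the integral of $F$ with respect to $\bigotimes_{j\ne i}\mu_j$, with the $i$-th argument fixed at $x$. Let $\nabla_iF(s)$ be the matrix with columns $\sqrt{\mu_i(x)}\,(F_{i,x}-\sum_y\mu_i(y)F_{i,y})$, $x\in\mathcal X$. It\^o's formula yields
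\[
F-\E F=\sum_{i}\int_0^\infty\nabla_iF\,dB_i .
\]

\begin{lemma}\label{lem:WF}
For all $s\ge0$,
\[
\Big\|\Big(\sum_i|\nabla_iF(s)|^2\Big)^{1/2}\Big\|_q\le\|F\|_q,\qquad \|\nabla_iF(s)\|_q\le e^{-s/q}\|F-F^{(i)}\|_q .
\]
The matrix $e^s\,\E(\nabla_iF(s))^{\otimes2}$ is nondecreasing in $s$.
If $i\in J$, the conditional expectation of $\nabla_iF(s)$ given $(\mu_j)_{j\in J}$ at time $s$ is $\nabla_i\E(F|\epsilon_j,\,j\in J)(s)$.
\end{lemma}
\begin{proof}
Under $\bigotimes_j\mu_j$, the number $|\nabla_iF|^2$ is the variance of the conditional expectation of $F$ given its $i$-th argument. By Bessel's inequality, $\sum_i|\nabla_iF|^2\le\int|F|^2\,d\bigotimes_j\mu_j$. Jensen's inequality gives the first bound. Next,
\[
(\nabla_iF)^{\otimes2}=\frac12\sum_{x\ne y}\mu_i(x)\mu_i(y)\,(F_{i,x}-F_{i,y})^{\otimes2},
\]
where $F_{i,x}-F_{i,y}$ is a martingale independent of $\mu_i$. This proves monotonicity. It also gives $|\nabla_iF|^q\le\sum_{x\ne y}\mu_i(x)\mu_i(y)|F_{i,x}-F_{i,y}|^q$, and taking expectations proves the second bound. The last claim holds because $\nabla_iF$ is linear in each $\mu_j$, $j\neq i$.
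\end{proof}

For a sequence $u=(u_i(s))_{i\le n}$ of integrands, define the path $M(u)_k=\sum_{i\le k}\int_0^\infty u_i\,dB_i$. Put $a_i=\nabla_iS_n/\tau$.
Identity \eqref{eqn:mart} also holds with $\int\nabla_i(\cdot)\,dB_i$ in place of $\cP_i$. By BDG, Lemma \ref{lem:WF} and \eqref{eqn:boundary}, the path $S-\tau M(a)$ is negligible. It remains to prove
\begin{align}
\cW\big(M(a),M(a)^g\big)\le C\sqrt d. \label{eqn:goal}
\end{align}

\underline{Blocks:}
For $0\le l\le L$, let $\cI_l$ be the partition of $\{1,\ldots,n\}$ into consecutive blocks of length $m=2^l$, the last of which may be shorter.
For $I\in\cI_l$, let $I^*$ be the union of $I$ and its neighbours, and let $\cG_I$ be generated by $(\mu_j)_{j\in I^*}$ at time $s$.
These $\sigma$-fields increase along nested blocks. For fixed $l$ they form three independent families, so \eqref{eqn:ros} applies to sums over $I\in\cI_l$.
We say that $u$ has \emph{level} $l$ if $u_i$ is $\cG_I$-measurable whenever $i\in I\in\cI_l$. We write $|u|_I^2=\sum_{i\in I}|u_i|^2$.

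For $i\in I\in\cI_l$, put $a_i^l=\E(a_i|\cG_I)$, and let $b^0=a^0$ and $b^l=a^l-a^{l-1}$. By finite memory, $a=a^L=\sum_{l\le L}b^l$.

\begin{lemma}\label{lem:levels}
For $I\in\cI_l$ and $m=2^l$, we have $\||b^l(s)|_I\|_q\le C\tau^{-1}\min\big(m^{3/2-\beta},\,e^{-\delta s}m^{1/q-\delta}\big)$.
\end{lemma}
\begin{proof}
For $i\in I$, we have $\tau(a_i-a_i^l)=\sum_{t\ge\min I}\nabla_i(X_t-\E(X_t|\epsilon_j,\,j\in I^*))$.
To the sum over $t\in I^*$ we apply the first bound of Lemma \ref{lem:WF}, then \eqref{eqn:ES} and \eqref{eqn:far}.
The sum over $t>I^*$ has $L_q$ norm at most $2m^{1-\beta}$ for each $i$, by the second bound of that lemma.
Hence $\tau\||a-a^l|_I\|_q\le Cm^{3/2-\beta}$, and the same bound follows for $b^l$ if $l\ge1$.
Moreover, $\tau\|a_i\|_q\le e^{-s/q}$, so $\tau\||b^l|_I\|_q\le2e^{-s/q}\sqrt m$ for all $l\ge0$.
The geometric mean of these two bounds, with weights $1-\delta q$ and $\delta q$, gives the second term of the minimum.
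\end{proof}

\subsection{Comparison of covariances}

In this subsection $s$ is fixed, and $\mu=(\mu_1,\ldots,\mu_n)$.
A \emph{piece} is a sequence $u$ of some level $l$, together with a constant $\gamma_u>0$ such that $|u|_I\le\gamma_u$ for all $I\in\cI_l$.
We put $V_u=\sum_i\E|u_i|^2$, and use the subscript $u$ for the objects of Lemma \ref{lem:filter} built from $\Omega_i=\E u_i^{\otimes2}$.
Let $\eta\le\gamma_u^{-2}$ and $h_i=H_{u,i}^\eta u_i$. Then $|h|_I\le1$. By \eqref{eqn:ros} and Lemma \ref{lem:filter}(b), every deterministic matrix $T$ satisfies
\begin{align}
\Big\|\Big(\sum_i|Th_i|^2\Big)^{1/2}\Big\|_p^2\le C\Big(\sum_i\E|Th_i|^2+\|T\|_\op^2\Big)\le C|T|^2. \label{eqn:hyper}
\end{align}

Let $N$ be a centered Gaussian path independent of $\mu$. We say that an $nd\times nd$ matrix $R=R(\mu)$ has \emph{velocity} $\psi$ if $\psi$ is a random path such that, for each value of $\mu$,
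\[
\E\big(\langle R,\nabla^2f(N)\rangle\,\big|\,\mu\big)=\E\big(\langle\psi,\nabla f(N)\rangle\,\big|\,\mu\big),\qquad f\in C_c^\infty(\R^{nd}).
\]
In this case we say that $R$ has \emph{cost} at most $\|\psi\|_{q,*}$.
By conditioning, $\psi$ may be taken to be a function of $(\mu,N)$. Costs are subadditive, and $R$ and $R^T$ have the same velocities.

Now let $u$ and $v$ be pieces of levels $l'\le l$, and suppose that
\begin{align}
\Cov(N)\succeq\tfrac14\big(\sA_u^{\otimes2}+\sA_v^{\otimes2}\big). \label{eqn:dom}
\end{align}
Then we can write $N=\frac12\sA_uZ_u+\frac12\sA_vZ_v+N'$, where $Z_u$, $Z_v$, $N'$ are independent and $Z_u$, $Z_v$ are standard normal.
By Gaussian integration by parts, a matrix of the form $T\sA_v^T$ has velocity $2TZ_v$, and likewise for $u$.

Fix $\alpha>0$, and call $I\in\cI_l$ \emph{good} if $|u|_I\le\alpha$. Write $\gamma=\gamma_v$. For $0<\eta\le\gamma_u^{-2}$ and $0<\eta'\le\gamma^{-2}$, let $P$ be the matrix
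\begin{align}
\sum_{I\text{ good}}\ \sum_{i\in I}\big(H_{u,i}^\eta u_i\big)\big(H_{v,i}^{\eta'}v_i\big)^T \label{eqn:P}
\end{align}
minus its expectation, and let $R(\eta,\eta')=\sA_uP\sA_v^T$.

\begin{proposition}\label{prop:pair}
For every $\varepsilon>0$, the cost of $R(\eta,\eta')$ is at most $C\sqrt{d\alpha\gamma}\,K^\varepsilon$, where
\[
K=2+\frac{\eta'}{d}\Big(V_v+\frac{\gamma^2}{\alpha^2}V_u\Big).
\]
\end{proposition}

\begin{proof}
Let $h_i=H_{u,i}^\eta u_i$. We apply the first inequality in \eqref{eqn:ros} to the sum over blocks, then the Cauchy--Schwarz inequality inside each block, and then Lemma \ref{lem:filter}(d) and \eqref{eqn:hyper}. For deterministic $T$ and $p\ge2$, this gives
\begin{gather}
\|TP\|_p\le C\gamma\sqrt{\eta'}\,|T|,\qquad \|TP^T\|_p\le C\alpha\sqrt\eta\,|T|, \label{eqn:P12}\\
\|TP\sA_{v,k}^T\|_p^2\le C\gamma^2\Big(\sum_i\E|Th_i|^2+\|T\|_\op^2\Big). \label{eqn:P3}
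\end{gather}
We also use that $\|TZ\|_p\le C\|T\|_p$ if $Z$ is standard normal and independent of the random matrix $T$.
We first derive three estimates and then combine them.

\underline{Direct bound:}
The matrix $R(\eta,\eta')$ has velocity $2\sA_vP^TZ_u$. By \eqref{eqn:P12} and Lemmas \ref{lem:chain} and \ref{lem:filter}(a), its cost is at most
\begin{align}
C\alpha\sqrt{\eta V_v}. \label{eqn:step0}
\end{align}

\underline{Halving $\eta'$:}
By Lemma \ref{lem:filter}(b), $R(\eta,\eta')-R(\eta,\eta'/2)$ has velocity $\sR_v^{\eta'/2}P^TZ_u$. By \eqref{eqn:P12} and Lemmas \ref{lem:chain} and \ref{lem:filter}(a,c), for any $p\ge q$ its cost is at most
\begin{align}
C\alpha\sqrt{d\eta/\eta'}\;(\eta'V_v/d)^{1/p}. \label{eqn:step1}
\end{align}

\underline{Halving $\eta$:}
We claim that the cost of $R(\eta,\eta')-R(\eta/2,\eta')$ is at most
\begin{align}
C\rho\,(1+\sigma/\rho)^\varepsilon,\qquad\text{where}\quad\rho=\gamma\sqrt{d\eta'/\eta},\quad\sigma^2=\eta(\gamma^2V_u+\alpha^2V_v). \label{eqn:step2}
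\end{align}
The difference equals $\frac12\sR P\sA_v^T$, where $\sR=\sA_u\sQ$ and $\sQ=\sQ_u^{\eta/2}$.
Its obvious velocity $\sR PZ_v$ is of size $\rho$ at each index, but its maximum may be too large. We therefore split it into windows, and integrate by parts in $Z_u$ on those windows where it is large.

Let $\Lambda=(1+\sigma/\rho)^{2q/(q-2)}$. Since $\E|u_i|^2\le1/\eta$, we can cut $\{1,\ldots,n\}$ into intervals $w$ such that $\sum_{i\in w}\E|u_i|^2$ is at most $2\Lambda d/\eta$, and at least $\Lambda d/\eta$ unless $w$ is the last interval. Call the other intervals \emph{full}. There are at most $\eta V_u/(\Lambda d)$ of them.
For full $w$, let $\Pi_w$ be the orthogonal projection onto the vectors $x$ which are supported in $w$ and satisfy $(\sR x)_{\max w}=0$. For the last interval, omit the second condition.
Then $\Pi_0=\Id-\sum_w\Pi_w$ is a projection of rank at most $\eta V_u/\Lambda$.

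Put $T^w=\sR\Pi_wP$. By Lemma \ref{lem:filter}(c), every path in the range of $T^w$ vanishes outside $w$. By \eqref{eqn:P12} and Lemma \ref{lem:chain},
\begin{align}
\|T^wZ_v\|_{p,*}\le C\rho\Lambda^{1/p},\qquad p>2. \label{eqn:window}
\end{align}
Let $\rho_1=\rho\Lambda^\varepsilon$ and $\varphi(x)=\min(1,(2-x)_+)$. For full $w$, define
\[
\phi_w=\varphi\big(|T^wZ_v|_*/\rho_1\big)\,\one\big\{\E(|T^wZ_v|_*\,|\,\mu)\le\rho_1\big\},
\]
and let $\phi_w=1$ for the last interval. By \eqref{eqn:window} with large $p$ and Markov's inequality, the event $\phi_w\ne1$ has probability at most $C\Lambda^{-q}$.
With the contraction $\Pi=\Pi_0+\sum_w(1-\phi_w)\Pi_w$, we have
\[
\sR P\sA_v^T=\sum_w\phi_wT^w\sA_v^T+\sA_u\sQ\,\Pi P\sA_v^T .
\]
The $\phi_w$ are Lipschitz in $Z_v$ and do not depend on $Z_u$. Integrating by parts in $Z_v$ in the first term, and in $Z_u$ in the second, we find that $\frac12\sR P\sA_v^T$ has velocity $\psi+\psi'$, where
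\[
\psi=\sum_wT^w\big(\phi_wZ_v-\nabla_{Z_v}\phi_w\big),\qquad\psi'=\sA_vP^T\Pi\,\sQ^TZ_u .
\]
By Jensen's inequality, $\sup_{|x|\le1}|T^wx|_*\le2\,\E(|T^wZ_v|_*\,|\,\mu)$. Hence $|\nabla_{Z_v}\phi_w|\le2$, and each full window contributes at most $6\rho_1$ to $\psi$ in the norm $|\cdot|_*$. These contributions have disjoint supports. Using \eqref{eqn:window} for the last window, we obtain $\|\psi\|_{q,*}\le C\rho_1$.

For $\psi'$, the orthogonality of the projections, H\"older's inequality and \eqref{eqn:P3} give
\begin{align*}
\|\psi'_k\|_q^2&\le C\|\Pi_0P\sA_{v,k}^T\|_q^2+\frac C\Lambda\sum_{w\text{ full}}\|\Pi_wP\sA_{v,k}^T\|_{2q}^2\\
&\le C\gamma^2\operatorname{rank}\Pi_0+\frac{C\gamma^2}{\Lambda}\Big(\sum_i\E|h_i|^2+\frac{\eta V_u}{\Lambda d}\Big)\le\frac{C\gamma^2\eta V_u}{\Lambda}\le\frac{C\sigma^2}\Lambda.
\end{align*}
By \eqref{eqn:P12}, we also have $\|\psi_k'-\psi_j'\|_q^2\le C\alpha^2\eta\sum_{j<i\le k}\E|v_i|^2$. Lemma \ref{lem:chain} yields $\|\psi'\|_{q,*}\le C\sigma\Lambda^{1/q-1/2}\le C\rho$. As $\varepsilon$ is arbitrary, \eqref{eqn:step2} follows.

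\underline{Combining the estimates:}
We decrease $(\eta,\eta')$ in steps, keeping $K$ at its initial value. Let $\varepsilon\le\frac14$ and $\vartheta=\eta'\gamma/(\eta\alpha)$.
If $\vartheta\le1$, halve $\eta$, which doubles $\vartheta$. Here $\rho^2=d\alpha\gamma\vartheta$ and $\sigma^2/\rho^2\le K/\vartheta^2$, so by \eqref{eqn:step2} the step costs at most $C\sqrt{d\alpha\gamma}\,\vartheta^{1/4}K^\varepsilon$. A whole run of such steps therefore costs at most $C\sqrt{d\alpha\gamma}\,K^\varepsilon$.
If $\vartheta>1$ and $\eta'V_v>d$, halve $\eta'$. By \eqref{eqn:step1} this costs at most $C\sqrt{d\alpha\gamma}\,K^\varepsilon$, and it happens at most $1+\log_2K$ times.
If $\vartheta>1$ and $\eta'V_v\le d$, stop. By \eqref{eqn:step0} the remaining matrix costs at most $C\sqrt{d\alpha\gamma}$.
The total is at most $C\sqrt{d\alpha\gamma}\,K^\varepsilon\log K$, which proves the proposition.
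\end{proof}

\subsection{Gaussian approximation (Theorem \ref{thm:main})}

\begin{proof}[Proof of \eqref{eqn:main1}]
By Section \ref{sec:reduction}, it suffices to prove \eqref{eqn:goal}. In this proof, $t$ denotes the integer part of $s$.

\underline{Decomposition into pieces:}
For $m=2^l\le m_*$ and $t\ge0$, put
\[
\varrho=\frac{e^{-\delta t}\sqrt m}{\tau},\qquad
\omega=\Big[e^{-t}\max\Big(\frac1m,\frac m{m_*}\Big)\Big]^{c_0},\qquad c_0=\min\Big(\frac\delta2,\frac1{q+2}\Big).
\]
There are at most $2n/m=2d\tau^q/m$ blocks in $\cI_l$. For $s\in[t,t+1)$, Lemma \ref{lem:levels} gives
\begin{align}
\sum_{I\in\cI_l}\E|b^l|_I^q\le Cd\,(e^{-t}/m)^{\delta q},\qquad
\sum_{I\in\cI_l}\E|b^l|_I^q\le Cd\,\Big(\frac{\omega^2}{1\vee\varrho}\Big)^{q-2}. \label{eqn:moments}
\end{align}
If $\varrho\le1$, the second bound follows from the first. If $\varrho>1$, it follows from
\[
m^{(3/2-\beta)q-1}=\Big(\frac{m^{2/(q+2)}}{\sqrt m}\Big)^{q-2}\le\Big(\frac{(m/m_*)^{2/(q+2)}e^{-\delta t}}{\varrho}\Big)^{q-2},
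\]
where we used $\beta=2q/(q+2)$.

For each integer $j\ge0$, define a piece $u$ of level $l$, indexed by $(l,j,t)$, by
\[
\lambda_u=2^{-j}\omega,\qquad\gamma_u=\frac{\lambda_u}{1\vee\varrho},\qquad
u_i(s)=b_i^l(s)\,\one\big(\gamma_u/2<|b^l(s)|_I\le\gamma_u\big),\quad i\in I\in\cI_l,
\]
for $s\in[t,t+1)$, and $u_i(s)=0$ for other $s$. The \emph{top part} of $b^l$ on $[t,t+1)$ is defined in the same way, with the condition $|b^l|_I>\omega/(1\vee\varrho)$.
Then $a$ is the sum of all pieces and all top parts. By \eqref{eqn:moments} and the definition of $\omega$,
\begin{align}
\gamma_u\le\lambda_u\le1,\qquad V_u\le Cd\lambda_u^{-q},\qquad\sum_u\lambda_u^\varepsilon\le C\quad\text{for each }\varepsilon>0, \label{eqn:pieces}
\end{align}
where the sum is over all triples $(l,j,t)$.

We retain the finitely many pieces with $j,t<j_0$, for a large integer $j_0$. Define
\[
U_i^u=\sA_uH_{u,i}^{1/\lambda_u}u_i,\qquad U_i=\sum_{u\text{ retained}}U_i^u,\qquad W(s)=\sum_i\int_0^sU_i\,dB_i .
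\]
Here the matrices $\sA_u$ and $H_{u,i}$ depend on $s$. Thus $W(s)$ is a path-valued martingale. We put $E=M(a)-W(j_0)$.

\underline{The remainder:}
We show that
\begin{align}
\|E\|_{q,*}+\|E^g\|_{q,*}\le C\sqrt d. \label{eqn:E}
\end{align}
If an integrand $u$ has level $l$ and vanishes outside $[t,t+1)$, then for $p\ge2$,
\begin{align}
\|M(u)\|_{p,*}\le C\Big(\int\sum_i\E|u_i|^2\,ds\Big)^{1/2}+C(l+1)\Big(\int\sum_{I\in\cI_l}\E|u|_I^p\,ds\Big)^{1/p}. \label{eqn:M}
\end{align}
Indeed, for sums of complete blocks this follows from \eqref{eqn:ros} and BDG. An initial segment of a block is a union of at most one block from each lower level. On each such level we bound the maximum by the $\ell_p$ sum, apply BDG, and use $\sum_{I'\subset I}|u|_{I'}^p\le|u|_I^p$.

By \eqref{eqn:moments}, a top part $u$ satisfies $\sum_i\E|u_i|^2\le Cd\omega^{q-2}$. By \eqref{eqn:M} with $p=q$, it contributes at most $C\sqrt d\,[\omega^{q/2-1}+(l+1)(e^{-t}/m)^\delta]$ to $\|E\|_{q,*}$. By Lemma \ref{lem:chain}, the same bound holds for the Gaussian version. These bounds sum over $(l,t)$ to at most $C\sqrt d$.
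The contribution of the pieces that were not retained tends to zero as $j_0\to\infty$, by BDG and dominated convergence. We fix $j_0$ so that it is at most $1$ in both terms of \eqref{eqn:E}.

Now let $u$ be a retained piece, $\lambda=\lambda_u$, and $p=4(q+1)$. It contributes $E^u=M(u)-W^u$, where $W^u=\sum_i\int U_i^u\,dB_i$.
By Lemma \ref{lem:filter}(d), $E_k^u=\sum_i\int\Phi_{k,i}u_i\,dB_i$. Hence BDG, \eqref{eqn:ros} and Lemma \ref{lem:filter}(c) give $\|E_k^u\|_p\le C\sqrt{d\lambda}$.
Put $\sigma_i^2=\int\E|u_i|^2ds\le\lambda$. By \eqref{eqn:pieces}, we can cut $\{1,\ldots,n\}$ into at most $C\lambda^{-q-1}$ intervals, each with $\sum\sigma_i^2\le2d\lambda$.
By BDG and \eqref{eqn:hyper}, $\|W_k^u-W_{k'}^u\|_p^2\le C\sum_{k'<i\le k}\sigma_i^2$. So, by Lemma \ref{lem:chain}, the oscillation of $W^u$ on each interval has $L_p$ norm at most $C\sqrt{d\lambda}$.
The oscillation of $M(u)$ is bounded by \eqref{eqn:M}, applied to the restriction of $u$ to the interval. Summing $p$-th powers over the intervals and using \eqref{eqn:moments}, we get
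\[
\|E^u\|_{p,*}\le C\lambda^{-(q+1)/p}\sqrt{d\lambda}+C(l+1)\big(\lambda^{p-q}\,d\,m^{-\delta q}\big)^{1/p}\le C\sqrt d\,\lambda^{1/4}.
\]
For $(E^u)^g$, the same bound follows directly from Lemmas \ref{lem:chain} and \ref{lem:filter}(a,c). Summation over $u$ proves \eqref{eqn:E}.

\underline{Transport:}
For $0\le s\le j_0$, let $N(s)$ be a centered Gaussian path, independent of the diffusions, with covariance
\[
\Cov(N(s))=\int_s^{j_0}\sum_i\E\,U_i(s')^{\otimes2}\,ds'+\Cov(E).
\]
We have $E=\sum_i\int(\sJ_ia_i-U_i)\,dB_i$, and $x^{\otimes2}\preceq2y^{\otimes2}+2(x-y)^{\otimes2}$ for all matrices $x,y$. With the monotonicity in Lemma \ref{lem:WF}, this gives
\[
\Cov(N(s))\succeq\frac12\int_s^\infty\sum_i\E(\sJ_ia_i(s'))^{\otimes2}\,ds'\succeq\frac12\sum_i\E(\sJ_ia_i(s))^{\otimes2}.
\]
The $b_i^l$ are martingale differences in $l$, so every piece satisfies $\E u_i^{\otimes2}\preceq\E(b_i^l)^{\otimes2}\preceq\E a_i^{\otimes2}$. Therefore \eqref{eqn:dom} holds with $N=N(s)$ for all pairs of pieces.

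Let $\Xi(s)=W(s)+N(s)$. By It\^o's formula, for $f\in C_c^\infty$ the function $\E f(\Xi(s))$ is absolutely continuous, with
\[
\frac{d}{ds}\E f(\Xi(s))=\frac12\E\big\langle R(s),\nabla^2f(\Xi(s))\big\rangle,\qquad R(s)=\sum_i\big(U_i^{\otimes2}-\E U_i^{\otimes2}\big).
\]
We show below that $R(s)$ has a velocity $\psi(s)$, relative to $N(s)$, with
\begin{align}
\int_0^{j_0}\|\psi(s)\|_{q,*}\,ds\le C\sqrt d. \label{eqn:cost}
\end{align}
All constructions involved are Borel in $s$.
Conditioning on the past at time $s$, we see that the laws of $\Xi(s)$ solve the continuity equation with the vector field $\frac12\E(\psi(s)\,|\,\Xi(s)=x)$.
By the superposition principle \citep[Thm.~8.2.1]{AGS}, a weakly continuous solution with a $q$-integrable field is the family of marginal laws of a random integral curve of that field.
Minkowski's inequality then gives $\cW(\Xi(0),\Xi(j_0))\le C\sqrt d$.
Now $\Xi(0)$ and $\Xi(j_0)$ are obtained from $W(j_0)^g$ and $W(j_0)$ by adding an independent copy of $E^g$. Together with \eqref{eqn:E}, this proves \eqref{eqn:goal}.

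\underline{The cost of a pair of pieces:}
It remains to prove \eqref{eqn:cost}. The matrix $R(s)$ is the sum of the centered matrices $\sum_iU_i^u(U_i^v)^T$ over all pairs of retained pieces with $t=\lfloor s\rfloor$.
By transposition, we may assume that $u$ and $v$ have levels $l'\le l$. Put $m'=2^{l'}$. The symbols $m$ and $\varrho$ refer to the level $l$.

By Lemma \ref{lem:levels} and the definition of $u$, for $I'\in\cI_{l'}$,
\[
\E|u|_{I'}^2\le C\kappa_u\,\frac{m'e^{-2\delta t}}{\tau^2},\qquad\kappa_u=(m')^{2/q-1}\min(x^2,x^{2-q}),\qquad x=\frac{\gamma_u\tau e^{\delta t}}{(m')^{1/q}} .
\]
As $j$ varies, $x$ runs through a geometric sequence. Hence, for fixed $t$ and $\varepsilon>0$, we have $\sum_u\kappa_u^\varepsilon\le C$.
For $I\in\cI_l$ it follows that $\E|u|_I^2\le\nu$, where $\nu=C\kappa_u\varrho^2$. We choose
\[
\alpha^2=6\nu+\lambda_u,
\]
and treat the good blocks and the remaining, bad, blocks separately.

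\emph{Bad blocks.}
The variable $\zeta_I=|u|_I^2/\lambda_u^2$ is a sum of three independent families of variables with values in $[0,1]$. By H\"older's inequality, $\E e^{\zeta_I/3}\le e^{\E\zeta_I}$, and thus $\E(e^{\zeta_I/3}-1)\le e^{\E\zeta_I}\E\zeta_I$.
On a bad block, $\zeta_I$ exceeds $z=6\E\zeta_I+1/\lambda_u\ge1$, and then $\zeta_I^p\le Ce^{-z/6}(e^{\zeta_I/3}-1)$. By \eqref{eqn:pieces}, for each $p\ge1$,
\[
\sum_I\E\,\zeta_I^p\,\one(I\text{ bad})\le Ce^{-1/(6\lambda_u)}V_u/\lambda_u^2\le Cd .
\]
By \eqref{eqn:ros}, it follows that $\|(\sum_{I\text{ bad}}|u|_I^2)^{1/2}\|_p\le C\sqrt d\,\lambda_u$.
Let $P'$ be the centered sum \eqref{eqn:P}, taken over the bad blocks, with $\eta=1/\lambda_u$ and $\eta'=1/\lambda_v$. The corresponding velocity is $\psi=2\sA_uP'Z_v$.
Since $\gamma_v\sqrt{\eta'}\le\sqrt{\lambda_v}$, the argument for \eqref{eqn:P12} and Lemma \ref{lem:filter}(d) give
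\[
\|\psi_k\|_p\le C\sqrt{d\lambda_v}\,\lambda_u,\qquad\|\psi_k-\psi_{k'}\|_p^2\le C\lambda_v\sum_{k'<i\le k}\E|u_i|^2 .
\]
By Lemma \ref{lem:chain} with $p=2(q+2)$, and \eqref{eqn:pieces}, the cost is at most $C\sqrt{d\lambda_u\lambda_v}$.

\emph{Good blocks.}
We apply Proposition \ref{prop:pair} with $\eta=1/\lambda_u$ and $\eta'=1/\lambda_v$.
If $6\nu\le\lambda_u$, then $\alpha\gamma_v\le\sqrt{2\lambda_u}\,\lambda_v$, and $K\le C(\lambda_u\lambda_v)^{-q-1}$ by \eqref{eqn:pieces}. For small $\varepsilon$, the cost is at most $C\sqrt d\,(\lambda_u\lambda_v)^{1/8}$.

If $6\nu>\lambda_u$, then $\alpha\gamma_v\le C\sqrt{\kappa_u}\,y$, where $y=\lambda_v(1\wedge\varrho)$. Moreover, $V_u\le2n\nu/m\le n\alpha^2/m$, so that
\[
K\le C\lambda_v^{-q-1}+\frac{\tau^q}{m\varrho^2}\le C\lambda_v^{-q-1}+4\Big(\frac{e^{\delta t}m_*}{m}\Big)^2 .
\]
We claim that $y\le(e^{-t}m/m_*)^c$. Recall that $\tau\ge m_*^{2/(q+2)}$. If $m\le\tau$, the claim follows from $\varrho\le e^{-\delta t}\tau^{-1/2}$. If $m>\tau$, then $1/m\le(m/m_*)^{2/(q+2)}$, and it follows from $\lambda_v\le\omega$.
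Since also $y\le\lambda_v$, we obtain $K\le Cy^{-C}$. For small $\varepsilon$, the cost is at most $C\sqrt d\,(\kappa_u\lambda_v)^{1/4}$.

In all cases, the pair costs at most $C\sqrt d\,(\lambda_u^{1/8}+\kappa_u^{1/4})\lambda_v^{1/8}$. We sum over $u$, then over $v$, and integrate over $s$. By \eqref{eqn:pieces}, this gives \eqref{eqn:cost}.
\end{proof}

\begin{proof}[Proof of \eqref{eqn:main2}]
We return to the original series and the original $(q,\beta)$, with $\Theta=1$.
The martingale differences $D_t^*=\sum_{h\ge0}\cP_tG_t(\beps_{t+h})$ have covariance $\Sigma_t$, as one sees by expanding each $G_t(\beps_h)$ into its projections.
The Gaussian versions of the pairs $(D_t,D_t^*)$ are independent over $t$. By \eqref{eqn:main1}, Lemma \ref{lem:chain} and the gluing of couplings, it suffices to show that
\begin{align}
\frac1n\sum_{t=1}^n\|D_t-D_t^*\|_2^2\le C(\Gamma/n)^{2\xi}. \label{eqn:DD}
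\end{align}
For this purpose we may assume $\beta\le\frac52$.

Put $G_j=0$ for $j>n$, and $\Delta_j=\|G_j(\beps_0)-G_{j-1}(\beps_0)\|_2$, so that $\sum_{j\ge2}\Delta_j\le2\Gamma$. Let $\Delta(t,m)=\sum_{t<j\le t+2m}\Delta_j$.
We have $D_t-D_t^*=\sum_{h\ge1}\cP_t(G_{t+h}-G_t)(\beps_{t+h})$.
The terms with $m\le h<2m$ have total $L_2$ norm at most $2m^{1-\beta}$, by \eqref{A1}.
Their total norm is also at most $\sqrt m\,\Delta(t,m)$, because $\sum_h\|\cP_t(G_j-G_{j-1})(\beps_{t+h})\|_2^2=\Delta_j^2$.

Let $m_t$ be the smallest power of two with $\Delta(t,m_t)\ge m_t^{1/2-\beta}$. If there is none, then $D_t=D_t^*$, and we omit this $t$.
We sum over powers of two $m$, using the first bound for $m\ge m_t$, and the second, with $\Delta(t,m)\le\Delta(t,m_t/2)$, for $m<m_t$. This gives $\|D_t-D_t^*\|_2\le Cm_t^{1-\beta}$.

Now select a maximal disjoint family among the intervals $(t,t+2m_t]$, greedily in order of increasing length.
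Every interval meets a selected one that is not longer. A selected interval, with index $t'$, meets at most $4m$ intervals with $m_t=m\ge m_{t'}$. Therefore
\[
\sum_tm_t^{-1/2-\beta}\le C\sum_{t'\text{ selected}}m_{t'}^{1/2-\beta}\le C\sum_{t'\text{ selected}}\Delta(t',m_{t'})\le C\Gamma .
\]
Since $m_t^{2-2\beta}=(m_t^{-1/2-\beta})^{2\xi}$ and $2\xi\le1$, Jensen's inequality yields \eqref{eqn:DD}.
\end{proof}

\subsection{Lower bounds (Theorem \ref{thm:lower})}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
By rescaling, it suffices to verify \eqref{A1} and \eqref{A2} up to constant factors.
Let $T_k=\sum_{t\le k}Y_t$ and $\mathcal E=\|S-T\|_{2,*}$. Let $e_j$ be the unit vectors, and let $\zeta_t$ be the standard normal quantile transform of $\epsilon_t$.

\underline{Part (i), exponent $\frac12-\frac1q$:}
This is the usual lattice obstruction, cf.\ \citet{GZ} and \citet{Zhai}.
Let $\tau=(n/d)^{1/q}$. Let the $X_t$ be iid, equal to each of the $2d$ vectors $\pm\tau e_j$ with probability $1/(4n)$, and zero otherwise. Then $\|X_t\|_q\le1$.
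Each coordinate of $S_n/\tau$ has variance $\frac12$, and vanishes with probability at least $\frac12$. Its $L_2$ distance from any $\mathcal N(0,\sigma^2)$ variable is thus at least $\max(|\sigma-2^{-1/2}|,c\sigma)$, which is bounded away from zero. Hence $\mathcal E\ge c\sqrt d\,\tau$.

\underline{Part (i), exponent $1-\frac1\beta$:}
Let $d'=\lfloor d/2\rfloor$, $m=\lfloor(n/d)^{1/\beta}\rfloor$ and $K=\lfloor(n/d)^{1-1/\beta}\rfloor$. Then $2md'K\le n$, and $K\asymp m^{\beta-1}$.
Divide the first $2md'K$ time points into $K$ rounds, and each round into $d'$ slots of length $2m$.
On the first half of slot $j$ in round $k$, let $X_t=\zeta_te_{2j-1}$, and let $Z_{k,j}$ be the sum of these $\zeta_t$ divided by $\sqrt m$. On the second half, let
\[
X_t=m^{1/2-\beta}f(Z_{k,j})\,e_{2j},\qquad f(z)=|z|-\E|\zeta_0| .
\]
After the last round, let $X_t=0$.
As $f$ is Lipschitz, $\theta_0\le C$, $\theta_h\le Cm^{-\beta}$ for $1\le h<2m$, and $\theta_h=0$ otherwise. So \eqref{A1} holds.

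Let $Z'_{k,j}$ be the increment of coordinate $2j-1$ of $T$ over round $k$, divided by $\sqrt m$. Define $Q,Q',L\in\R^{d'}$ by
\[
Q_j=\sum_{k\le K}f(Z_{k,j}),\qquad Q_j'=\sum_{k\le K}f(Z_{k,j}'),\qquad L_j=m^{\beta-3/2}\langle T_n,e_{2j}\rangle .
\]
Then $\|Q-L\|_2\le m^{\beta-3/2}\mathcal E$ and $\|Q-Q'\|_2\le2Km^{-1/2}\mathcal E$.
Now $Q'$ is an even function of $T$, while $L$ is odd, and $T$ has a symmetric law. Hence $\E\langle Q',L\rangle=0$, and $\|L\|_2\le\|L-Q'\|_2$. It follows that
\begin{align}
\|Q\|_2\le2\|Q-L\|_2+\|Q-Q'\|_2 . \label{eqn:parity}
\end{align}
The left side is $c\sqrt{d'K}$, and the right side is at most $CKm^{-1/2}\mathcal E$. Thus $\mathcal E\ge c\sqrt{dm/K}\ge c\sqrt n\,(d/n)^{1-1/\beta}$.

For a stationary example with $d=2$, take $Z_t=m^{-1/2}\sum_{h=0}^{m-1}\zeta_{t-h}$ and $X_t=(\zeta_t,\,m^{1/2-\beta}f(Z_t))$.
Let $Q=\sum_{t=m}^nf(Z_t)$. Define $Q'$ in the same way from the first coordinate of $T$, and let $L=m^{\beta-1/2}\langle T_n-T_{m-1},e_2\rangle$.
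The Hermite expansion of the even function $f$ gives $\Cov(f(Z_t),f(Z_{t'}))\ge c\Cov(Z_t,Z_{t'})^2$. So $\|Q\|_2\ge c\sqrt{nm}$ for $n\ge n_0$.
The right side of \eqref{eqn:parity} is now at most $Cnm^{-1/2}\mathcal E$, and hence $\mathcal E\ge cm/\sqrt n\ge cn^{1/\beta-1/2}$.

\underline{Part (ii):}
For integers $m$ and $n'$ with $2m-1\le n'\le n$, let
\[
X_t=(-1)^{\lfloor t/m\rfloor}m^{-\beta}\sum_{h=0}^{2m-1}\zeta_{t-h}\quad\text{for }t\le n',\qquad X_t=0\quad\text{for }t>n'.
\]
Then \eqref{A1} holds, and the left side of \eqref{A2} is at most $Cn'm^{-1/2-\beta}$.
The signs cancel over any $2m$ consecutive times. So at most $4m-2$ of the $\zeta_i$ appear in $S_n$, each with a coefficient of modulus at most $m^{1-\beta}$. Thus $\|S_n\|_2^2\le2n'm^{2-2\beta}$.
On the other hand, $\|T_n\|_2^2=\sum_t\Sigma_t=4n'm^{2-2\beta}$. Hence $\mathcal E\ge c\sqrt{n'}\,m^{1-\beta}$.
For $\beta\le\frac52$, take $n'=n$ and $m=\lceil(n/\Gamma)^{2/(2\beta+1)}\rceil$. For $\beta>\frac52$, take $n'=\lfloor\Gamma\rfloor$ and $m=1$. In both cases, $\mathcal E\ge c\sqrt n\,(\Gamma/n)^\xi$.
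\end{proof}

\end{document}
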